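\documentclass[11pt, letterpaper, oneside, reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{goal}{Goal}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\F}{\mathcal{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\dF}{d_{\mathcal{F}}}
\newcommand{\deF}{\delta_{\mathcal{F}}}
\newcommand{\step}[1]{\par\vspace{0.2cm}\noindent\underline{Step #1:}}

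\subjclass[2020]{57R30, 53C24, 37C85, 22E40}

\begin{document}

\title{The Lie algebras of rigid Lie foliations with dense leaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which real Lie algebras are the model of an infinitesimally rigid Lie foliation with dense leaves on a compact manifold. They are exactly the perfect Lie algebras that have a basis with algebraic structure constants. The answer is the same if infinitesimal rigidity is replaced by rigidity, and our examples have both properties. This completes a theorem of Geudens and Zeiser, who found infinitesimally rigid examples for compact semisimple Lie algebras without $\mathfrak{so}(3)$ factors.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\F$ be a foliation on a compact manifold $M$. One says that $\F$ is \emph{rigid} if its conjugates under diffeomorphisms of $M$ fill a $C^\infty$-neighborhood of $\F$ in the space of all foliations. The linearized problem is controlled by the complex $\big(\Omega^\bullet(\F,N\F),d_\nabla\big)$ of leafwise forms with values in the normal bundle, where $\nabla$ is the Bott connection. Accordingly, $\F$ is \emph{infinitesimally rigid} if $H^1(\F,N\F)=0$. Hamilton \cite{Hamilton} showed that $\F$ is rigid when this vanishing is witnessed by tame homotopy operators.

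\vspace{0.2cm}

The classical rigid foliations are of two kinds. There are Hausdorff foliations whose generic leaf has vanishing first Betti number \cite{Epstein,Hamilton}, and there are foliations coming from hyperbolic dynamics \cite{Nicolau,Katok}. Only the former are Riemannian. Looking for Riemannian examples with non-compact leaves, Geudens and Zeiser \cite{GZ} considered Lie $\g$-foliations with dense leaves, which are the building blocks in Molino's theory. They proved that infinitesimal rigidity forces the Lie algebra $\g$ to be perfect. By suspending dense Kazhdan subgroups of compact Lie groups, they constructed infinitesimally rigid examples whenever $\g$ is compact and semisimple without $\mathfrak{so}(3)$ factors. They asked whether these examples are rigid, and whether other perfect Lie algebras occur.

For compact $\g$, both questions are close to known results on group actions. A foliation near a suspension is the suspension of a nearby action, so the examples of \cite{GZ} are rigid by the theorem of Fisher and Margulis \cite{FM} on isometric actions of Kazhdan groups. Factors $\mathfrak{so}(3)$ can be approached through isometric actions of irreducible lattices, which were studied by Lubotzky and Zimmer \cite{LZ} and by Fisher \cite{Fisher}. Suspension does not produce a compact manifold when the group is not compact, and we know of no earlier example with non-compact $\g$.

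\begin{goal}
Find all Lie algebras that model a rigid, or an infinitesimally rigid, Lie foliation with dense leaves on a compact manifold.
\end{goal}

In \S\ref{sec:two}, we collect what we need about Lie foliations and Hamilton's theorem. In \S\ref{sec:three}, we show that there is an arithmetic obstruction besides perfectness (see Prop.~\ref{prop:perfect} and Prop.~\ref{prop:algebraic}). We say that a real Lie algebra is \emph{defined over a number field} if its structure constants in some basis are algebraic numbers.

\begin{thmA}
Let $\F$ be a Lie $\g$-foliation with dense leaves on a compact manifold. If $\F$ is rigid or infinitesimally rigid, then $\g$ is perfect and defined over a number field.
\end{thmA}

The second condition does not follow from the first, see Ex.~\ref{ex:transcendental}. In \S\ref{sec:four} and \S\ref{sec:five}, we show that nothing else stands in the way (see Thm.~\ref{thm:main}). Below, $\dF$ is the leafwise differential, $\deF$ is its formal adjoint and $\|\cdot\|$ is the $L^2$-norm.

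\begin{thmB}
Let $\g\neq0$ be perfect and defined over a number field. Then there is a Lie $\g$-foliation $\F$ with dense leaves on a compact manifold such that, for some constant $C$,
\[
\|\alpha\|\leq C\big(\|\dF\alpha\|+\|\deF\alpha\|\big)\qquad\text{for all }\alpha\in\Omega^1(\F).
\]
\end{thmB}

This estimate yields tame homotopy operators. We thus obtain our main result.

\begin{thmC}
For a finite-dimensional real Lie algebra $\g$, the following are equivalent:
\begin{enumerate}
\item Some compact manifold has an infinitesimally rigid Lie $\g$-foliation with dense leaves.
\item Some compact manifold has a rigid Lie $\g$-foliation with dense leaves.
\item $\g$ is perfect and defined over a number field.
\end{enumerate}
In that case, the same foliation can be used in $(1)$ and $(2)$.
\end{thmC}

Thus every semisimple Lie algebra occurs, and so do $\mathfrak{sl}(n,\R)\ltimes\R^n$ for $n\geq2$, the Euclidean algebras $\mathfrak{so}(n)\ltimes\R^n$ for $n\geq3$, and the Poincar\'e algebra. Rigidity in $(2)$ is meant among all foliations, not only among Lie or Riemannian ones.

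\vspace{0.2cm}

Let us outline the proof of Thm.~B. As in \cite{Cornulier,GZ}, we use restriction of scalars, but from a number field with a large number $m$ of complex places. This gives a homogeneous Lie $\g$-foliation on a manifold $Y$ of finite volume. (The compact version of this construction is classical, see \cite{MN}.) In \S\ref{sec:four}, we prove $L^2$-estimates on $Y$. In place of property (T), we use two commuting groups which each have a spectral gap by \cite{Clozel,CWS}. This mechanism is familiar from the cohomology of product groups \cite{Shalom}.

The main difficulty is that $Y$ may have cusps. For $\mathfrak{sl}(2,\R)\ltimes\R^2$, no choice of arithmetic data avoids them. In \S\ref{sec:five}, we construct a vector field tangent to the leaves that pushes points into the cusps. Its flow shrinks volume at a rate proportional to $m$, while it distorts leafwise lengths at a rate independent of $m$. The flow lets us embed $Y\times S^3$ in a compact manifold with a Lie foliation, and for large $m$ the difference between the two rates lets us carry the estimates over. Several ingredients here are borrowed. Proper functions without critical points at infinity on arithmetic quotients go back to Raghunathan \cite{Rag}. Ours is built from heights of subspaces as in \cite{Grayson,EMM}, and its derivatives are controlled by the link between heights and instability \cite{Burnol} and by an argument of Kempf and Ness \cite{KN}. The idea that the small volume of cusps makes forms of low degree square integrable underlies Borel's stability theorem \cite{BorelStable}.

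\vspace{0.2cm}

Thm.~C classifies Lie algebras, not foliations. We do not decide whether every infinitesimally rigid Lie foliation with dense leaves is rigid. We also make no attempt to minimize the dimension of the leaves.

\section{Background on Lie foliations and rigidity}\label{sec:two}

Manifolds have no boundary. Since Thm.~C is trivial for $\g=0$, we assume throughout that $\g\neq0$. The letters $c$ and $C$ denote positive constants that may change from line to line.

\subsection{Lie foliations}\label{sec:Lie}

A Lie $\g$-foliation $\F$ on $M$ is given by $T\F=\ker\omega$, where $\omega\in\Omega^1(M,\g)$ is non-singular (i.e.\ pointwise surjective) and satisfies the Maurer-Cartan equation
\[
d\omega+\tfrac12[\omega,\omega]=0.
\]
We write $\big(\Omega^\bullet(\F),\dF\big)$ for the complex of leafwise forms and $H^\bullet(\F)$ for its cohomology. We use the following standard facts for $M$ compact and connected, see \cite[\S4.3]{MM}.
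\begin{enumerate}[i)]
\item The form $\omega$ identifies $\big(\Omega^\bullet(\F,N\F),d_\nabla\big)$ with $\big(\Omega^\bullet(\F)\otimes\g,\dF\big)$. So $\F$ is infinitesimally rigid if and only if $H^1(\F)=0$.
\item A vector field $V$ is projectable, i.e.\ its flow preserves $\F$, if and only if $\omega(V)$ is constant on leaves. In particular, projectable fields span $TM$. If the leaves are dense, then projectable fields modulo $\Gamma(T\F)$ form a Lie algebra isomorphic to $\g$. In that case $\g$ is an invariant of the conjugacy class of $\F$.
\item The leaf closures are the fibers of a fiber bundle. So the leaves are dense if and only if every $u\in C^\infty(M)$ with $\dF u=0$ is constant.
\end{enumerate}

\subsection{A criterion for rigidity}

Fix a Riemannian metric on the compact manifold $M$. Let $\|\cdot\|_k$ be the Sobolev norms, with $\|\cdot\|=\|\cdot\|_0$. A linear operator $h$ is \emph{tame} if there is $r$ such that $\|h\alpha\|_k\leq C_k\|\alpha\|_{k+r}$ for all $k$. For the next theorem, see also \cite[\S1.5.2]{Asaoka} and the account of Hamilton's proof in \cite[\S A.2]{Marcut}.

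\begin{thm}[Hamilton \cite{Hamilton}]\label{thm:Hamilton}
Let $\F$ be a foliation on a compact manifold. Assume that there are tame linear operators $h_i:\Omega^i(\F,N\F)\to\Omega^{i-1}(\F,N\F)$ for $i=1,2$ such that $d_\nabla h_1+h_2d_\nabla=\mathrm{Id}$ on $\Omega^1(\F,N\F)$. Then $\F$ is rigid.
\end{thm}

Let $\deF$ be the formal adjoint of $\dF$ for the $L^2$-product on $M$. It is a first order operator that differentiates only along the leaves.

\begin{defi}
The foliation $\F$ has a \emph{spectral gap in degree one} if there is $C$ such that
\begin{equation}\label{eq:gap}
\|\alpha\|\leq C\big(\|\dF\alpha\|+\|\deF\alpha\|\big)\qquad\text{for all }\alpha\in\Omega^1(\F).
\end{equation}
\end{defi}

The passage from an a priori estimate to tame operators is also due to Hamilton. We include a proof in the case that we need.

\begin{prop}\label{prop:criterion}
A Lie foliation on a compact manifold with a spectral gap in degree one is infinitesimally rigid and rigid.
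\end{prop}

\begin{proof}
Consider $\Delta=\dF\deF+\deF\dF$ on $\Omega^1(\F)$. Let $\nabla^\F$ be the leafwise Levi-Civita connection, and let $W\subset L^2$ be the completion of $\Omega^1(\F)$ for $\|\alpha\|_W^2=\|\alpha\|^2+\|\nabla^\F\alpha\|^2$. The difference $\Delta-(\nabla^\F)^*\nabla^\F$ is a leafwise operator of order at most one. Together with \eqref{eq:gap}, this gives $\langle\Delta\alpha,\alpha\rangle\geq c\|\alpha\|_W^2$. By the Lax-Milgram lemma, $\Delta:W\to W^*$ is an isomorphism.

Let $V$ be a projectable vector field, and let $U_s$ be the pullback of leafwise forms by its flow. Both $U_s$ and its $L^2$-adjoint are automorphisms of $W$, so $U_s$ also acts on $W^*$. The operator $\Delta_s=U_s\Delta U_{-s}$ is a leafwise differential operator of order two whose coefficients are smooth in $s$. Hence $s\mapsto\Delta_s$ is a smooth path of isomorphisms $W\to W^*$. For $\alpha\in\Omega^1(\F)$, we have
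\[
U_s\Delta^{-1}\alpha=\Delta_s^{-1}U_s\alpha,
\]
and the right hand side is a smooth path in $W$. Differentiating $k$ times at $s=0$ gives $\|\mathcal{L}_V^k\Delta^{-1}\alpha\|\leq C_k\|\alpha\|_k$, where the Lie derivative is taken in the sense of distributions. Choose finitely many projectable fields $V_i$ spanning $TM$. Then $\sum_i\mathcal{L}_{V_i}^{2k}$ is elliptic, so
\[
\|\Delta^{-1}\alpha\|_{2k}\leq C_k\|\alpha\|_{2k}\qquad\text{for all }k.
\]
Thus $\Delta$ is bijective on $\Omega^1(\F)$ with tame inverse. Since $\dF\deF$ commutes with $\Delta$, the tame operators $h_1=\deF\Delta^{-1}$ and $h_2=\Delta^{-1}\deF$ satisfy $\dF h_1+h_2\dF=\mathrm{Id}$. We conclude by \S\ref{sec:Lie}~i) and Thm.~\ref{thm:Hamilton}.
\end{proof}

\section{Obstructions for rigidity of Lie foliations}\label{sec:three}

In this section, $\F$ is a Lie $\g$-foliation with dense leaves on a compact manifold $M$, defined by $\omega\in\Omega^1(M,\g)$. Note that $M$ is connected. We prove the two halves of Thm.~A in turn.

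\subsection{Perfectness}

\begin{prop}\label{prop:perfect}
If $\F$ is rigid or infinitesimally rigid, then $\g$ is perfect.
\end{prop}

\begin{proof}
The infinitesimally rigid case is \cite[Thm.~A]{GZ}. Assume that $\g$ is not perfect; we show that $\F$ is not rigid. Pick $\xi\in\g^*$ vanishing on $[\g,\g]$ and $x\in\g$ with $\xi(x)=1$. The one-form $\theta=\xi\circ\omega$ is closed and nowhere zero. There are arbitrarily $C^\infty$-small closed one-forms $\eta$ such that $\theta+\eta$ has rational periods. For such $\eta$, the form $\omega'=\omega+\eta\otimes x$ is non-singular. On $\ker\omega'$ the form $\omega$ takes values in $\R x$, so $d\omega'=-\frac12[\omega,\omega]$ vanishes there. Hence $\ker\omega'$ defines a foliation $\F'$ close to $\F$. A multiple of $\xi\circ\omega'=\theta+\eta$ is the differential of a submersion $M\to S^1$, which is constant on the leaves of $\F'$. These leaves are therefore not dense, so $\F'$ is not conjugate to $\F$.
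\end{proof}

\subsection{An arithmetic obstruction}

We deform $\F$ by moving the transcendental numbers that occur in its holonomy. The same idea gives the classical fact that locally rigid lattices have algebraic entries. In our case, the Lie group has to move as well.

\begin{prop}\label{prop:algebraic}
If $\F$ is rigid or infinitesimally rigid, then $\g$ is defined over a number field.
\end{prop}

\begin{proof}
We proceed in four steps.

\step{1} We construct a family of groups and of holonomy homomorphisms.

By Ado's theorem, we may assume that $\g\subset\mathfrak{gl}(n,\R)$. Since $\g$ is perfect by Prop.~\ref{prop:perfect}, it is the Lie algebra of an algebraic subgroup $\mathbf{G}\subset GL_n$ over $\R$, see \cite[Cor.~7.9]{BorelLAG}. Integrating $\omega$ on the universal cover gives a map $D:\widetilde M\to\mathbf{G}(\R)$ and a homomorphism $h:\pi_1(M)\to\mathbf{G}(\R)$ with
\[
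D^{-1}dD=\omega,\qquad D(\gamma x)=h(\gamma)D(x).
\]
There is a finitely generated ring $R\subset\R$ such that $\mathbf{G}$ comes from a smooth closed subgroup scheme $\mathcal{G}\subset GL_{n,R}$ whose Lie algebra is a free $R$-module. As $\pi_1(M)$ is finitely generated, we can enlarge $R$ so that $h$ takes values in $\mathcal{G}(R)$.

Write the fraction field of $R$ as $K=\Q(t^0_1,\ldots,t^0_r)(a)$, where $t^0\in\R^r$ is a transcendence basis and $a$ is algebraic over it. We may assume $r\geq1$, since otherwise $K$ is a number field and we are done. Because $a$ is a simple root of its minimal polynomial, it extends to an analytic root $a(t)$ for $t$ near $t^0$. This identifies $K$ with a field of germs of analytic functions at $t^0$, which is stable under the derivatives $\partial_i=\partial/\partial t_i$. On a small ball $B$ around $t^0$, we get ring homomorphisms $\mathrm{ev}_t:R\to\R$ depending analytically on $t$. Here $\mathrm{ev}_{t^0}$ is the inclusion, and $\mathrm{ev}_t$ has algebraic values if $t\in\Q^r$.

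Let $G_t\subset GL(n,\R)$ be the group of real points of $\mathcal{G}$ with respect to $\mathrm{ev}_t$, and set $h_t=\mathrm{ev}_t\circ h:\pi_1(M)\to G_t$. A basis of the Lie algebra of $\mathcal{G}$ identifies the Lie algebra $\g_t$ of $G_t$ with $(\R^q,\mu_t)$. The bracket $\mu_t$ has coefficients in $K$, and $\g_t$ is defined over a number field for $t\in B\cap\Q^r$. So it suffices to show that $\g_t\cong\g$ for all $t$ near $t^0$.

\step{2} We extend $\omega$ to a smooth family of Maurer-Cartan forms $\omega_t\in\Omega^1(M,\g_t)$.

This is the Ehresmann-Thurston argument. Since $\mathcal{G}$ is smooth over $R$, the Jacobian criterion shows that $\widehat G=\{(g,t):g\in G_t\}$ is a submanifold of $GL(n,\R)\times B$ that submerses onto $B$. The quotient of $\widetilde M\times\widehat G$ by the action $\gamma\cdot(x,g,t)=(\gamma x,h_t(\gamma)g,t)$ then submerses onto $M\times B$, and $D$ defines a section over $M\times\{t^0\}$. As $M$ is compact, this section extends over $M\times B$ after shrinking $B$. We obtain a smooth family of $h_t$-equivariant maps $D_t:\widetilde M\to G_t$, and we set $\omega_t=D_t^{-1}dD_t$. For $t$ near $t^0$, this form is non-singular and defines a Lie $\g_t$-foliation $\F_t$.

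\step{3} We conclude if $\F$ is rigid.

For $t$ near $t^0$, the foliation $\F_t$ is conjugate to $\F$. So it has dense leaves, and $\g_t\cong\g$ by \S\ref{sec:Lie}~ii).

\step{4} We conclude if $\F$ is infinitesimally rigid.

Fix $i$ and let a dot denote $\partial_i$ at $t^0$. The operator $d_\omega=d+[\omega,\cdot\,]$ squares to zero, and differentiating the Maurer-Cartan equation gives
\[
d_\omega\dot\omega=-\tfrac12\dot\mu(\omega,\omega).
\]
Hence $\dot\omega$ is closed along the leaves. Since $H^1(\F)=0$, there is $f:M\to\g$ such that $\dot\omega-d_\omega f$ vanishes on $T\F$. So $\dot\omega-d_\omega f=A\omega$ for some $A:M\to\mathrm{End}(\g)$, and
\[
dA\wedge\omega-\tfrac12A[\omega,\omega]+[\omega,A\omega]=-\tfrac12\dot\mu(\omega,\omega).
\]
Contracting with vectors in $T\F$ shows that $\dF A=0$, so $A$ is constant. What remains is
\[
\dot\mu(x,y)=A[x,y]-[Ax,y]-[x,Ay].
\]
In other words, $\dot\mu=A\cdot\mu_{t^0}$ for the natural action of $\mathfrak{gl}(q,\R)$ on brackets. This is a linear system for $A$ with coefficients in $K\subset\R$. It has a real solution, so it has a solution in $K$. Viewing elements of $K$ as germs, we get analytic matrices $A_i(t)$ with
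\[
\partial_i\mu_t=A_i(t)\cdot\mu_t\qquad\text{for all $t$ near $t^0$}.
\]
Along a segment $t(s)$ starting at $t^0$, solve $g'(s)=\sum_it_i'(s)A_i(t(s))g(s)$ with $g(0)=\mathrm{Id}$. Then $\mu_{t(s)}$ and $g(s)\cdot\mu_{t^0}$ solve the same linear initial value problem, so they agree. This shows that $\g_t\cong\g$.
\end{proof}

\section{Lie foliations on arithmetic quotients}\label{sec:four}

From now on, $\g$ is perfect and defined over a number field. In this section, we construct a Lie $\g$-foliation with good $L^2$-estimates on a manifold of finite volume.

\subsection{The homogeneous foliation}\label{sec:setup}

Write $\g=\fl\otimes_k\R$, where $\fl$ is a Lie algebra over a number field $k\subset\R$. We regard $\fl$ as a Lie algebra over $\Q$, and take all further tensor products over $\Q$. Then $\fl$ is perfect, and $\fl\otimes\R=\g\oplus\g'$ is a direct sum of two perfect ideals. In the Levi decomposition $\fl=\mathfrak{s}\ltimes\fn$, the radical $\fn$ is nilpotent. So $\fl$ is the Lie algebra of a $\Q$-group $\mathbf{L}=\mathbf{S}\ltimes\mathbf{N}$, with $\mathbf{S}$ semisimple and simply connected and $\mathbf{N}$ unipotent. The Lie groups $\mathbf{L}(\R)$ and $\mathbf{L}(\C)$ are connected. We fix an embedding $\mathbf{S}\subset SL_n$ over $\Q$ and Euclidean inner products on $\fl\otimes\R$ and $\fl\otimes\C$.

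Now let $m\geq2$ be an integer, to be chosen in \S\ref{sec:closing}. The field $F=\Q(2^{1/(2m+1)})$ has one real embedding $\sigma_0$ and, up to conjugation, $m$ complex embeddings $\sigma_1,\ldots,\sigma_m$. Let $\mathcal{O}$ be its ring of integers. We set
\[
L=\mathbf{L}(F\otimes\R)=L_0\times L_1\times\cdots\times L_m,\qquad L_0=\mathbf{L}(\R),\quad L_j=\mathbf{L}(\C)\ \text{ for }j\geq1.
\]
The groups $S,S_j,N,N_j$ are defined likewise, and $\fl_j$ is the Lie algebra of $L_j$.

The group $\Gamma_S=\mathbf{S}(F)\cap SL_n(\mathcal{O})$ is a lattice in $S$ by the theorem of Borel and Harish-Chandra, and it preserves a full $\mathbb{Z}$-lattice $\Lambda\subset\fn\otimes F$, see \cite{BorelArith}. Replace $\Lambda$ by a sufficiently divisible multiple. Then $\Gamma_N=\exp\Lambda$ is a group by the Baker-Campbell-Hausdorff formula, and it is a cocompact lattice in $N$. With $\Gamma=\Gamma_S\ltimes\Gamma_N$, we define
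\[
Y=L/\Gamma.
\]
This is a connected manifold of finite invariant volume, and $Y\to S/\Gamma_S$ is a bundle with compact fibers.

We identify elements of $\bigoplus_j\fl_j$ with the vector fields on $Y$ generating the left action. These fields are divergence free and trivialize $TY$. The orthogonal sum of the chosen inner products makes $Y$ a complete Riemannian manifold. Projecting the right invariant form $-dg\,g^{-1}$ to the factor $\g\subset\fl_0$ gives a non-singular Maurer-Cartan form $\omega\in\Omega^1(Y,\g)$. Its kernel is spanned by the perfect Lie algebra
\[
\h=\g'\oplus\fl_1\oplus\cdots\oplus\fl_m.
\]
To be able to close the cusps later, we pass to
\[
M^\circ=Y\times S^3,\qquad S^3=SU(2).
\]
The pullback of $\omega$ defines a Lie $\g$-foliation $\F$ on $M^\circ$, whose tangent bundle is trivialized by $\h\oplus\mathfrak{su}(2)$. We write $\|\cdot\|_\circ$ for the $L^2$-norms of the product metric on $M^\circ$.

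\subsection{Spectral gaps}

Let $L^2_0$ denote the square integrable functions of mean zero. We rely on two results from representation theory. The first is Clozel's property $(\tau)$ \cite[Thm.~3.1]{Clozel}, combined with strong approximation.

\begin{thm}\label{thm:Clozel}
Let $\mathbf{G}$ be a simply connected, absolutely almost simple group over a number field $F'$. Let $\Gamma'\subset\mathbf{G}(F')$ be a congruence subgroup and $v$ a complex place of $F'$. Then $\mathbf{G}(F'_v)$ has no almost invariant vectors in $L^2_0\big(\mathbf{G}(F'\otimes\R)/\Gamma'\big)$.
\end{thm}

\begin{thm}[{\cite[Cor.~1.4]{CWS}}]\label{thm:relT}
Let a Lie group $H$ act by automorphisms on a connected, simply connected nilpotent Lie group $U$. Assume that for every closed, connected, $H$-invariant subgroup $U'$ with $[U,U]\subset U'\neq U$, the closure of the image of $H$ in $GL(U/U')$ is not amenable. Then every unitary representation of $H\ltimes U$ with almost invariant vectors has a non-zero $U$-invariant vector.
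\end{thm}

\begin{lemma}\label{lem:gap}
For $j\geq1$, the group $L_j$ has no almost invariant vectors in $L^2_0(Y)$.
\end{lemma}

\begin{proof}
The ring $\mathcal{O}$ is dense in the product of all archimedean completions of $F$ but one. Hence $N_j\Gamma_N$ is dense in $N$. Since $N_j$ is normal in $L$, it follows that the $N_j$-invariant vectors in $L^2_0(Y)$ form the subspace $L^2_0(S/\Gamma_S)$.

Because $\fl_j$ is perfect, $S_j$ acts non-trivially on each quotient $N_j/U'$ as in Thm.~\ref{thm:relT}. Its image is then a closed, non-compact semisimple subgroup, which is not amenable. So $L_j$ has no almost invariant vectors in the orthogonal complement of $L^2_0(S/\Gamma_S)$.

Over $F$, the group $\mathbf{S}$ is a product of restrictions of scalars of simply connected, absolutely almost simple groups $\mathbf{G}_i$ over finite extensions $F_i$ of $F$. The group $\Gamma_S$ contains a product of congruence subgroups $\Gamma_i$ with finite index. So $L^2_0(S/\Gamma_S)$ embeds in $L^2_0(\prod_iY_i)$, where $Y_i=\mathbf{G}_i(F_i\otimes\R)/\Gamma_i$. The latter space is a finite orthogonal sum of tensor products, each with at least one factor $L^2_0(Y_i)$. For every $i$, the group $S_j$ contains $\mathbf{G}_i(F_{i,v})$ for a complex place $v$ above $\sigma_j$. By Thm.~\ref{thm:Clozel}, it has no almost invariant vectors in any of the summands.
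\end{proof}

\begin{prop}\label{prop:open}
There is a constant $C$ such that the following hold on $M^\circ$.
\begin{enumerate}
\item If $u$ is smooth and $u,\dF u\in L^2$, then $\inf_{a\in\R}\|u-a\|_\circ\leq C\|\dF u\|_\circ$.
\item If $\alpha\in\Omega^1(\F)$ and $\alpha,\dF\alpha\in L^2$, then $\inf_{u\in C^\infty(M^\circ)}\|\alpha-\dF u\|_\circ\leq C\|\dF\alpha\|_\circ$.
\end{enumerate}
\end{prop}

\begin{proof}
Averaging over $Y$ gives an orthogonal splitting $L^2(M^\circ)=L^2(S^3)\oplus\mathcal{H}$ that is invariant under $L\times SU(2)$. As a representation of $L$, the space $\mathcal{H}$ is a multiple of $L^2_0(Y)$. So $L_j$ has no almost invariant vectors in $\mathcal{H}$ for $j\geq1$. Let $d_j$ be the distributional differential in the directions of $\fl_j$. As $L_j$ is connected, we have $\|gf-f\|_\circ\leq C\|d_jf\|_\circ$ for $g$ in any fixed compact subset of $L_j$. Therefore
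\begin{equation}\label{eq:poincare}
\|f\|_\circ\leq C\|d_jf\|_\circ\qquad\text{for }j\geq1\text{ and }f\in\mathcal{H}\text{ with }d_jf\in L^2.
\end{equation}
Item $(1)$ follows from \eqref{eq:poincare} and the Poincar\'e inequality on $S^3$.

For $(2)$, note that $L\times SU(2)$ preserves $\F$. It acts by pullback on square integrable leafwise forms, strongly continuously and commuting with $\dF$. Convolving with an approximate identity, we may assume that all derivatives of the coefficients of $\alpha$ along this action lie in $L^2$. For the same reason, it is enough to find $u\in L^2$ with $\dF u\in L^2$ that satisfies the estimate. The splitting above, applied to coefficients in the frame $\h\oplus\mathfrak{su}(2)$, commutes with $\dF$. So we can treat the two summands separately.

If $\alpha$ has coefficients in $L^2(S^3)$, then $\alpha=\xi+\zeta$ with $\xi:S^3\to\h^*$ and $\zeta\in\Omega^1(S^3)$. Up to sign, $\xi\circ[\cdot,\cdot]$ and $d\zeta$ are components of $\dF\alpha$. Since $\h$ is perfect, $\|\xi\|_\circ\leq C\|\dF\alpha\|_\circ$. Since $H^1(S^3)=0$, Hodge theory gives $u\in C^\infty(S^3)$ with $\|\zeta-du\|_\circ\leq C\|\dF\alpha\|_\circ$.

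Now let $\alpha$ have coefficients in $\mathcal{H}$. Split $\h\oplus\mathfrak{su}(2)=\fa\oplus\fb$ into the ideal $\fa=\fl_1$ and the sum $\fb$ of the other factors, which contains $\fl_2$. By \eqref{eq:poincare}, the closed operator $d_1:\mathcal{H}\to\fa^*\otimes_\R\mathcal{H}$ is injective with closed range. Let $\Pi$ be the orthogonal projection onto this range. The operators $\Pi$ and $Q=d_1^{-1}\Pi$ are bounded, and they commute with the flow of every $E\in\fb$ because $[\fa,\fb]=0$. For $E\in\fb$, put
\[
\rho_E=(\iota_E\dF\alpha)|_\fa=E(\alpha|_\fa)-d_1\big(\alpha(E)\big).
\]
Then $u=Q(\alpha|_\fa)$ satisfies
\[
Eu-\alpha(E)=Q\rho_E,\qquad E\big(\alpha|_\fa-d_1u\big)=(1-\Pi)E(\alpha|_\fa)=(1-\Pi)\rho_E.
\]
The first identity bounds the $\fb$-component of $\alpha-\dF u$ by $C\|\dF\alpha\|_\circ$. The second one, together with \eqref{eq:poincare} for $j=2$, does the same for the $\fa$-component.
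\end{proof}

\section{Constructing rigid Lie foliations with dense leaves}\label{sec:five}

We now embed $(M^\circ,\F)$ in a compact foliated manifold and transfer Prop.~\ref{prop:open} to it. The dependence of constants on $m$ matters here. We call a constant \emph{uniform} if it does not depend on $m$.

\subsection{Heights and unstable flags}

Fix a Hermitian product on $\C^n$ that is invariant under a maximal compact subgroup $U\subset\mathbf{S}(\C)$. Scale it so that the standard generator of $\wedge^n\C^n$ has norm one. Let $X_1,\ldots,X_p$ be a basis of the real vector space $\mathfrak{p}=i\,\mathrm{Lie}(U)$. These elements act by Hermitian operators on
\[
\mathcal{E}=\wedge^1\C^n\oplus\cdots\oplus\wedge^{n-1}\C^n.
\]
The ring of $\mathbf{S}$-invariant polynomials on $\mathcal{E}$ is generated by a finite set $\mathcal{P}$ of non-constant polynomials with integer coefficients, which we take to be homogeneous in each summand of $\mathcal{E}$. Their common zero set is the null cone $\mathcal{N}$. It consists of the vectors whose $\mathbf{S}(\C)$-orbit has $0$ in its closure, and it is stable under multiplying the components by arbitrary scalars. None of these objects depends on $m$.

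\begin{lemma}\label{lem:KN}
There is $c_0>0$ such that every unit vector $v\in\mathcal{N}$ satisfies
\[
\sum_a\langle X_av,v\rangle^2>0\qquad\text{and}\qquad\sum_a\big(|X_av|^2-\langle X_av,v\rangle^2\big)\geq c_0.
\]
\end{lemma}

\begin{proof}
The first inequality is from \cite{KN}. If it fails, then for each $X\in\mathfrak{p}$ the convex function $t\mapsto|e^{tX}v|^2$ is critical at $0$. As $\mathbf{S}(\C)=U\exp\mathfrak{p}$, the orbit of $v$ then stays outside the open unit ball, contradicting $v\in\mathcal{N}$.

The terms of the second sum are non-negative. If they all vanish, then $v$ is a common eigenvector of $\mathfrak{p}$, hence of the semisimple Lie algebra $\mathfrak{s}\otimes\C$. So $X_av=0$ for all $a$, contradicting the first inequality. Compactness of the unit sphere of $\mathcal{N}$ gives $c_0$.
\end{proof}

For a finite place $\nu$ of $F$, let $|\cdot|_\nu$ be the normalized absolute value, and also the maximum norm on $\wedge^iF^n$ in the standard basis. With $e_0=1$ and $e_j=2$ for $j\geq1$, the product formula reads $\prod_j|\sigma_jx|^{e_j}\prod_\nu|x|_\nu=1$ for $x\in F^\times$. Given $g=(g_0,\ldots,g_m)\in S$ and an $F$-subspace $A\subset F^n$ with Pl\"ucker vector $w\in\wedge^{\dim A}F^n$, set
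\[
\deg_gA=-\sum_{j=0}^me_j\log|g_j\sigma_j(w)|-\sum_\nu\log|w|_\nu.
\]
This does not depend on the choice of $w$, and it vanishes for $A=0$ and $A=F^n$. We have the standard inequality
\begin{equation}\label{eq:supermodular}
\deg_gA+\deg_gA'\leq\deg_g(A+A')+\deg_g(A\cap A').
\end{equation}
Indeed, take Pl\"ucker vectors $x$, $x\wedge y$, $x\wedge z$, $x\wedge y\wedge z$ of $A\cap A'$, $A$, $A'$, $A+A'$, with $x,y,z$ decomposable. At every place we have $|x|\,|x\wedge y\wedge z|\leq|x\wedge y|\,|x\wedge z|$, which is Hadamard's inequality in the quotient by $A\cap A'$.

Put $\kappa(A)=\dim A\,(n-\dim A)$ and $\epsilon=n^{-2}$. For $0\neq A\neq F^n$, define
\[
b_A(g)=\frac{\deg_gA}{\kappa(A)},\qquad b(g)=\max_Ab_A(g).
\]
By Northcott's theorem, only finitely many $b_A$ exceed a given number somewhere on a given compact subset of $S$. So $b$ is well defined and continuous. Since $b_A(g\gamma)=b_{\gamma A}(g)$ for $\gamma\in\Gamma_S$, the function $b$ descends to $S/\Gamma_S$.

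\begin{lemma}\label{lem:flag}
The function $b$ has the following properties.
\begin{enumerate}
\item The sets $\{b\leq T\}\subset S/\Gamma_S$ are compact.
\item If $b(g)>0$, then the subspaces $A$ with $b_A(g)\geq(1-\epsilon)b(g)$ form a flag.
\item There is $T_0>0$, depending on $m$, with the following property. If $b(g)\geq T_0$ and $w_1,\ldots,w_l$ are Pl\"ucker vectors of distinct members of this flag, then $\sum_ig_j\sigma_j(w_i)\in\mathcal{N}$ for every $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(1)$ Let $b(g)\leq T$ and $0\neq w\in\mathcal{O}^n$. Since $|w|_\nu\leq1$ for all $\nu$, the bound for the line $Fw$ gives $\prod_j|g_j\sigma_j(w)|^{e_j}\geq e^{-(n-1)T}$. So the non-zero vectors of the lattices $g\mathcal{O}^n\subset(F\otimes\R)^n$ stay away from $0$. The claim follows from Mahler's criterion for arithmetic quotients of semisimple groups \cite[\S8]{BorelArith}.

$(2)$ Suppose that $A,A'$ are two such subspaces, neither containing the other. Then
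\[
\kappa(A)+\kappa(A')-\kappa(A+A')-\kappa(A\cap A')=2\dim\frac{A}{A\cap A'}\,\dim\frac{A'}{A\cap A'}\geq2.
\]
Every subspace $A''$ satisfies $\deg_gA''\leq\kappa(A'')b(g)$. So \eqref{eq:supermodular} yields
\[
(1-\epsilon)\big(\kappa(A)+\kappa(A')\big)\leq\kappa(A)+\kappa(A')-2.
\]
This is impossible because $\kappa\leq n^2/4$.

$(3)$ Let $A_i$ be the subspace of $w_i$, and put $w=\sum_iw_i$. The $w_i$ have distinct degrees by $(2)$. Suppose that $P(w)\neq0$ for some $P\in\mathcal{P}$. Then $P$ only involves the summands containing the $w_i$, say with degrees $k_i$, not all zero. By invariance and integrality of $P$,
\[
|\sigma_jP(w)|=|P(g_j\sigma_j(w))|\leq C\prod_i|g_j\sigma_j(w_i)|^{k_i},\qquad|P(w)|_\nu\leq\prod_i|w_i|_\nu^{k_i},
\]
where $C$ depends only on $\mathcal{P}$. The product formula gives
\[
(2m+1)\log C\geq\sum_ik_i\deg_gA_i\geq(1-\epsilon)b(g).
\]
This fails if $b(g)$ is large. In that case $P(g_j\sigma_j(w))=\sigma_jP(w)=0$ for all $P\in\mathcal{P}$.
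\end{proof}

\subsection{A leafwise flow on the cusps}

\begin{prop}\label{prop:flow}
There are uniform constants $c_1,C_1>0$ such that the following holds for every $m\geq2$. There exist a proper continuous function $\beta:Y\to[0,\infty)$, smooth on $\{\beta>0\}$, a bounded smooth vector field $Z$ on $\{\beta>0\}$ with $\omega(Z)=0$, and $T>0$, such that on $\{\beta\geq T\}$ we have:
\begin{enumerate}
\item $Z\beta>0$,
\item $\operatorname{div}Z\leq-c_1m$,
\item $|[Z,E]|\leq C_1|E|$ for all $E\in\h$.
\end{enumerate}
\end{prop}

\begin{proof}
In this proof, all constants $c$ and $C$ are uniform.

\step{1} We define $\beta$ by smoothing the maximum $b$.

Fix a smooth function $\chi:\R\to[0,\infty)$ with $\chi=0$ on $(-\infty,1-\epsilon]$, $\chi'>0$ on $(1-\epsilon,\infty)$ and $\chi(1)=1$. Where $b>0$, let $\beta>0$ be the solution of
\[
\sum_A\chi(b_A/\beta)=1.
\]
The sum is locally finite. As a function of $\beta$, it has negative derivative wherever it is positive. It is at least $1$ for $\beta=b$, and it vanishes for $\beta=b/(1-\epsilon)$. So $\beta$ is well defined and smooth, with $b\leq\beta\leq b/(1-\epsilon)$. Put $\beta=0$ where $b\leq0$. Then $\beta$ descends to $S/\Gamma_S$, and we pull it back to $Y$. It is proper by Lemma~\ref{lem:flag}~$(1)$.

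Fix $g\in S$ with $\beta(g)>0$, and let $A_1,\ldots,A_l$ be the subspaces with $b_A(g)\geq(1-\epsilon)\beta(g)$. They belong to the flag of Lemma~\ref{lem:flag}~$(2)$, so $l<n$. Write $b_i=b_{A_i}$ and $\kappa_i=\kappa(A_i)$. Near $g$, we have
\[
\beta=\Phi(b_1,\ldots,b_l),
\]
where $\Phi$ is the smooth function on $(0,\infty)^l$ defined by $\sum_i\chi(x_i/\Phi(x))=1$. It depends only on $\chi$ and $l$, is non-decreasing in each variable, and is homogeneous of degree one. Let $\Phi_i$ and $\Phi_{ii'}$ be its partial derivatives at $(b_1(g),\ldots,b_l(g))$. All ratios $b_i(g)/\beta(g)$ lie in $[1-\epsilon,1]$. So Euler's identity and homogeneity give
\begin{equation}\label{eq:Phi}
\Phi_i\geq0,\qquad1\leq\sum_i\Phi_i\leq2,\qquad|\Phi_{ii'}|\leq C/\beta(g).
\end{equation}

\step{2} We compute derivatives and define $Z$.

For $j\geq1$, let $X_{ja}\in\fl_j\subset\h$ be the copy of $X_a$. Let $w_i$ be a Pl\"ucker vector of $A_i$, and let $v_{ij}$ be the unit vector in the direction of $g_j\sigma_j(w_i)$. The function $b_i$ is a sum of functions of the separate factors $g_j$, and for $j\geq1$ the summand is $-\kappa_i^{-1}\log|g_j\sigma_j(w_i)|^2$. Therefore
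\begin{equation}\label{eq:derivatives}
X_{ja}b_i=-\frac{2}{\kappa_i}\langle X_av_{ij},v_{ij}\rangle,\qquad
X_{ja}^2b_i=-\frac{4}{\kappa_i}\big(|X_av_{ij}|^2-\langle X_av_{ij},v_{ij}\rangle^2\big).
\end{equation}
An element $E=(E_0,\ldots,E_m)\in\h$ acts on these functions through its image in the Lie algebra of $S$. As $X_{ja}b_i$ is a fixed smooth function of the line $\C v_{ij}$, we have
\begin{equation}\label{eq:bounds}
|X_{ja}b_i|\leq C,\qquad|EX_{ja}b_i|\leq C|E_j|,\qquad|Eb_i|\leq C\sum_{j=0}^m|E_j|\leq C\sqrt m\,|E|.
\end{equation}
We define
\[
Z=\sum_{j=1}^m\sum_{a=1}^pz_{ja}X_{ja},\qquad z_{ja}=X_{ja}\beta.
\]
Then $\omega(Z)=0$, and $|z_{ja}|\leq C$ by \eqref{eq:Phi} and \eqref{eq:bounds}.

\step{3} We check $(1)$, $(2)$ and $(3)$ where $\beta$ is large.

Assume that $\beta(g)\geq2T_0$, so that $b(g)\geq T_0$. By Lemma~\ref{lem:flag}~$(3)$, every linear combination of $v_{1j},\ldots,v_{lj}$ lies in $\mathcal{N}$. This applies to the non-zero vector $v_j=\sum_i(\Phi_i/\kappa_i)^{1/2}v_{ij}$. The $v_{ij}$ lie in distinct summands of $\mathcal{E}$, so \eqref{eq:derivatives} gives $z_{ja}=-2\langle X_av_j,v_j\rangle$. By Lemma~\ref{lem:KN}, we get $Z\beta=\sum_{j,a}z_{ja}^2>0$, which is $(1)$.

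Next, apply the second inequality of Lemma~\ref{lem:KN} to each $v_{ij}$. With \eqref{eq:Phi}--\eqref{eq:bounds}, it gives
\[
\operatorname{div}Z=\sum_{j,a}\Big(\sum_i\Phi_iX_{ja}^2b_i+\sum_{i,i'}\Phi_{ii'}(X_{ja}b_i)(X_{ja}b_{i'})\Big)\leq-cm+\frac{Cm}{\beta}.
\]
This proves $(2)$ with $c_1=c/2$ once $\beta$ is large.

Finally, for $E\in\h$ we have
\[
[Z,E]=\sum_{j,a}z_{ja}[X_{ja},E_j]-\sum_{j,a}(Ez_{ja})X_{ja},
\]
where
\[
|Ez_{ja}|=\Big|\sum_i\Phi_iEX_{ja}b_i+\sum_{i,i'}\Phi_{ii'}(X_{ja}b_i)(Eb_{i'})\Big|\leq C|E_j|+\frac{C\sqrt m}{\beta}|E|.
\]
So the $\fl_j$-component of $[Z,E]$ has norm at most $C|E_j|+C\sqrt m\,|E|/\beta$. Summing squares over $j$ gives $|[Z,E]|\leq C(1+m/\beta)|E|$. This proves $(3)$ for $\beta\geq m$.
\end{proof}

\subsection{Closing the cusps}\label{sec:closing}

We now fix $m\geq2$ such that
\begin{equation}\label{eq:m}
c_1m\geq4C_1+4.
\end{equation}
From here on, constants may depend on $m$. If $Y$ is compact, we take $T>\max\beta$. Then the hypersurface $\Sigma$ below is empty and $M=M^\circ$.

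By Prop.~\ref{prop:flow}, the set $\Sigma=\{\beta=T\}\subset Y$ is a compact hypersurface transverse to $Z$. The flow $\phi_t$ of $Z$ exists on $\{\beta\geq T\}$ for all $t\geq0$, because $Z$ is bounded and $\beta$ increases along it. Since $\beta$ is proper and $Z\beta>0$, every backward orbit in $\{\beta\geq T\}$ reaches $\Sigma$. So we have a diffeomorphism
\[
\Sigma\times[0,\infty)\to\{\beta\geq T\}:(x,t)\mapsto\phi_t(x).
\]
The equality $\omega(Z)=0$ and the Maurer-Cartan equation imply that $\mathcal{L}_Z\omega=0$. Hence, in these coordinates, $\omega$ is the pullback of its restriction $\omega_\Sigma$ to $\Sigma$, and $\omega_\Sigma$ is non-singular.

Let $B_r\subset\R^4$ be the open ball of radius $r$. We glue $\Sigma\times B_1$ to $M^\circ$ along
\[
\{\beta>T\}\times S^3\overset{\sim}{\longrightarrow}\Sigma\times(B_1\setminus\{0\}):(\phi_t(x),\theta)\mapsto(x,e^{-t}\theta).
\]
The result is a compact connected manifold $M$, with $M^\circ=M\setminus(\Sigma\times\{0\})$. The form $\omega$ extends over $\Sigma\times B_1$ as the pullback of $\omega_\Sigma$. So $\F$ extends to a Lie $\g$-foliation on $M$, still denoted by $\F$. On $\Sigma\times B_1$, its leaves are the products of the leaves of $\ker\omega_\Sigma$ with $B_1$. We fix a Riemannian metric on $M$ and write $\|\cdot\|$ for its $L^2$-norms.

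\begin{lemma}\label{lem:restriction}
For every leafwise form $\alpha$ on $M$ of degree at most $2$, we have $\|\alpha\|_\circ\leq C\|\alpha\|$.
\end{lemma}

\begin{proof}
The two metrics are comparable on compact subsets of $M^\circ$. So we may work in the coordinates $(x,t,\theta)$ with $t\geq1$, and use the product metric on $\Sigma\times B_1$. Let $\xi\in\ker\omega$ be a tangent vector to $Y$ at a point of $\Sigma$, and view $\xi(t)=(\phi_t)_*\xi$ as a path in $\h$. By Prop.~\ref{prop:flow}~$(3)$ we have $|\xi'(t)|\leq C_1|\xi(t)|$, hence $|\xi(t)|\geq e^{-C_1t}|\xi|$.

A vector tangent to $\F$ at $(x,t,\theta)$ has the form $v+a\partial_t+\zeta$, with $v\in\ker\omega_\Sigma$ and $\zeta\in T_\theta S^3$. Its $Y$-component is $(\phi_t)_*(v+aZ)$. So its length in $M^\circ$ is at least $ce^{-C_1t}(|v|+|a|+|\zeta|)$, whereas its length in $M$ is at most $|v|+|a|+|\zeta|$. For forms of degree at most $2$, this gives the pointwise bound
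\[
|\alpha|_\circ^2\leq Ce^{4C_1t}|\alpha|^2.
\]
By Prop.~\ref{prop:flow}~$(2)$, the volume element of $M^\circ$ is at most $Ce^{-c_1mt}\,dx\,dt\,d\theta$. That of $M$ is $e^{-4t}\,dx\,dt\,d\theta$. The lemma now follows from \eqref{eq:m}.
\end{proof}

\subsection{The main result}

\begin{thm}\label{thm:main}
The Lie $\g$-foliation $\F$ on the compact manifold $M$ has dense leaves and a spectral gap in degree one. In particular, it is infinitesimally rigid and rigid.
\end{thm}

\begin{proof}
For $0<r<1$, put $U_r=\Sigma\times B_r$ and $M_r=M\setminus U_r$. A subscript on a norm indicates the domain of integration. Since $M_r$ is a compact subset of $M^\circ$, we have $\|\cdot\|_{M_r}\leq C_r\|\cdot\|_\circ$.

\step{1} For every $u\in C^\infty(M)$, we have $\inf_{a\in\R}\|u-a\|\leq C\|\dF u\|$.

By Prop.~\ref{prop:open}~$(1)$ and Lemma~\ref{lem:restriction}, there is $a\in\R$ with $\|u-a\|_{M_{1/4}}\leq C\|\dF u\|$. Each ball $\{x\}\times B_{1/2}$ lies in a leaf. We apply the Poincar\'e inequality
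\[
\|f\|^2_{B_{1/2}}\leq C\big(\|f\|^2_{B_{1/2}\setminus B_{1/4}}+\|df\|^2_{B_{1/2}}\big)
\]
to $f=u-a$ on these balls and integrate over $\Sigma$. This proves Step 1. By \S\ref{sec:Lie}~iii), it follows that the leaves of $\F$ are dense.

\step{2} For $\alpha\in\Omega^1(\F)$ and $\tau>\|\dF\alpha\|$, there is $u\in C^\infty(M)$ with $\|\alpha-\dF u\|\leq C\tau$.

By Prop.~\ref{prop:open}~$(2)$ and Lemma~\ref{lem:restriction}, there is $u_1\in C^\infty(M^\circ)$ with
\[
\|\alpha-\dF u_1\|_{M_{1/8}}\leq C\tau.
\]
Choose $e\in\R^4$ with $|e|=1/2$, and consider the leafwise translations $f_s(x,z)=(x,z+se)$ on $U_{1/4}$ for $0\leq s\leq1$. The map $f_1$ sends $U_{1/4}$ into $M_{1/4}$. So we can define a smooth function on $U_{1/4}$ by
\[
u_2=f_1^*u_1-\int_0^1f_s^*(\iota_e\alpha)\,ds.
\]
Cartan's formula gives
\[
\alpha-\dF u_2=f_1^*(\alpha-\dF u_1)-\int_0^1f_s^*(\iota_e\dF\alpha)\,ds,
\]
hence $\|\alpha-\dF u_2\|_{U_{1/4}}\leq C\tau$.

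It remains to patch $u_1$ and $u_2$. Let $\Omega=\{1/8<|z|<1/4\}\subset\R^4$. On $\Sigma\times\Omega$, the function $w=u_1-u_2$ satisfies $\|\dF w\|_{\Sigma\times\Omega}\leq C\tau$. Let $\overline w(x)$ be the mean of $w$ over $\{x\}\times\Omega$, viewed as a function on $U_{1/4}$. Differentiation under the integral sign and the Poincar\'e inequality on $\Omega$ give
\[
\|\dF\overline w\|_{U_{1/4}}\leq C\tau,\qquad\|w-\overline w\|_{\Sigma\times\Omega}\leq C\tau.
\]
Fix a smooth $\psi:M\to[0,1]$ that equals $1$ near $M_{1/4}$ and $0$ near the closure of $U_{1/8}$. Then $u=\psi u_1+(1-\psi)(u_2+\overline w)$ is smooth on $M$, and
\[
\alpha-\dF u=\psi(\alpha-\dF u_1)+(1-\psi)(\alpha-\dF u_2-\dF\overline w)-(w-\overline w)\dF\psi.
\]
Each term has norm at most $C\tau$. This proves Step 2.

\step{3} The estimate \eqref{eq:gap} holds.

Take $\alpha$, $\tau$ and $u$ as in Step 2. By Step 1, we can add a constant to $u$ so that $\|u\|\leq C\|\dF u\|$. Then
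\[
\|\dF u\|^2=\langle u,\deF\alpha\rangle-\langle\dF u,\alpha-\dF u\rangle\leq C\|\dF u\|\big(\|\deF\alpha\|+\tau\big).
\]
Hence $\|\alpha\|\leq\|\dF u\|+C\tau\leq C(\|\deF\alpha\|+\tau)$. Letting $\tau$ decrease to $\|\dF\alpha\|$ gives \eqref{eq:gap}. The last assertion of the theorem follows from Prop.~\ref{prop:criterion}.
\end{proof}

\begin{proof}[Proof of Thm.~C]
Each of $(1)$ and $(2)$ implies $(3)$ by Prop.~\ref{prop:perfect} and Prop.~\ref{prop:algebraic}. If $(3)$ holds, then the foliation of Thm.~\ref{thm:main} satisfies both $(1)$ and $(2)$.
\end{proof}

\subsection{Concrete examples}

\begin{ex}
For $\g=\mathfrak{so}(3)$, let $\mathbf{L}$ be the group of norm one Hamilton quaternions over $\Q$. The lattice $\Gamma\subset SU(2)\times SL(2,\C)^m$ is cocompact, because the quaternions remain a division algebra over the real field $F$. So condition \eqref{eq:m} is not needed, and $m=2$ suffices.
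\end{ex}

\begin{ex}
For $\g=\mathfrak{sl}(2,\R)\ltimes\R^2$, we can take $\Gamma=SL_2(\mathcal{O})\ltimes\mathcal{O}^2$, which is not cocompact. Another form of $\g$ would not help. The Levi factor of any form acts faithfully on its two-dimensional radical, so it is split.
\end{ex}

\begin{ex}\label{ex:transcendental}
Let $V_1,\ldots,V_4$ be copies of the standard representation of $\mathfrak{sl}(2,\R)$, and let $\mathfrak{z}=\R^2$ be a trivial one. Given distinct $\lambda_1,\ldots,\lambda_4\in\R$, make $\fn_\lambda=V_1\oplus\cdots\oplus V_4\oplus\mathfrak{z}$ a Lie algebra whose only non-zero brackets are
\[
[v,w]=\det(v,w)\,(1,\lambda_i)\in\mathfrak{z},\qquad v,w\in V_i.
\]
Then $\g_\lambda=\mathfrak{sl}(2,\R)\ltimes\fn_\lambda$ is perfect, with radical $\fn_\lambda$ and $[\fn_\lambda,\fn_\lambda]=\mathfrak{z}$. It is a quotient of the semidirect product of $\mathfrak{sl}(2,\R)$ with four Heisenberg algebras, which is perfect and defined over $\Q$. Composing a Maurer-Cartan form from Thm.~B with the quotient map, we see that every $\g_\lambda$ models a Lie foliation with dense leaves on a compact manifold.

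For $\xi\in\mathfrak{z}^*$, the Pfaffian of $\xi\circ[\cdot,\cdot]$ on $\fn_\lambda/\mathfrak{z}$ is the binary quartic $\prod_i(\xi_1+\lambda_i\xi_2)$. If $\g_\lambda$ is defined over a number field, then so is this quartic in suitable coordinates, and the cross-ratio of the $\lambda_i$ is algebraic. So for $\lambda=(0,1,2,\pi)$, Lie $\g_\lambda$-foliations with dense leaves on compact manifolds exist, but none of them is rigid or infinitesimally rigid.
\end{ex}

\end{document}
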